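\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vprod}[1]{\left\langle #1\right\rangle}
\newcommand{\pfrac}[2]{\left(\frac{#1}{#2}\right)}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Moments of generalized Kloosterman sums]{Moments of generalized Kloosterman sums of half-integral weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_{\alpha,\beta}(m,n,c)$ be a Kloosterman sum for the Weil representation of an even lattice of odd rank, with $mn\neq0$. We evaluate its mean square over the moduli $c\le X$ with a power-saving error term. This settles the half-integral weight analogue of a conjecture of Li and Sarnak. When $mn$ is a square we do the same for the moments of every order. The method also gives a power-saving asymptotic formula for the Weyl sums over the roots of any reducible separable cubic, and of any product of distinct linear polynomials.
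\end{abstract}

\maketitle

\section{Introduction}

In 1948, Weil \cite{weil} showed that the Kloosterman sum
\[
S(m,n,c)=\sum_{d(c)^\times}e_c(m\bar d+nd),\qquad e_c(x)=e(x/c),\quad e(x)=e^{2\pi ix},
\]
has square-root cancellation for prime $c$. How large these sums really are as $c$ varies is a more delicate question. Li and Sarnak \cite[(1.13)]{LS} conjectured that
\begin{equation}\label{eq:LS}
\sum_{c\le X}\frac{|S(m,m,c)|^2}{c^2}\sim C_m\log X,\qquad C_m>0,
\end{equation}
for each $m\ne0$, and they related this to the number variance of the Laplace spectrum of the modular surface. Fouvry and Michel \cite{FM} gave upper and lower bounds for such moments. The orders of magnitude were recently determined by Jiang and Lau \cite{JL} and by Xi \cite{xi}. The asymptotic formula \eqref{eq:LS} is open.

Here we solve the corresponding problem in half-integral weight. Let $L$ be an even lattice of rank $g$ and determinant $\Delta$, with quadratic form $q(x)=\frac12\vprod{x,x}$ and dual lattice $L'$. Let $\rho_{\alpha\beta}$, for $\alpha,\beta\in L'/L$, be the matrix coefficients of its Weil representation, and let $\kappa\in\frac g2+\Z$ be the weight. For integers $m,n$ with $\frac m{2\Delta}\in\Z+q(\alpha)$ and $\frac n{2\Delta}\in\Z+q(\beta)$, put
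\begin{equation}\label{eq:def}
S_{\alpha,\beta}(m,n,c)=e^{-\pi i\kappa/2}\sum_{d(c)^\times}\bar\rho_{\alpha\beta}(\tilde\gamma)\,e_{2\Delta c}(ma+nd),
\end{equation}
where $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ and $\tilde\gamma=(\gamma,\sqrt{cz+d})$. For odd $g$, Andersen, Anderson, and Woodall \cite{AAW} established the Weil bound for these sums under a mild condition on $m$. First moments in half-integral weight can be studied by spectral methods (see \cite{byk,louvel}). We know of no earlier asymptotic formula for a higher moment.

\begin{theorem}\label{thm:square}
There is an absolute constant $\delta>0$ with the following property. If $g$ is odd and $mn\ne0$ then
\[
\sum_{c\le X}\frac{|S_{\alpha,\beta}(m,n,c)|^2}{c}=
\begin{cases}
CX+O(X^{1-\delta})&\text{if $mn$ is not a square},\\
CX\log X+C'X+O(X^{1-\delta})&\text{if $mn$ is a square},
\end{cases}
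\]
for some constants $C>0$ and $C'$.
\end{theorem}

By partial summation, the analogue of \eqref{eq:LS} holds as stated when $mn$ is not a square, and with $(\log X)^2$ in place of $\log X$ otherwise. In the second case, which includes the diagonal $m=n$, we can evaluate all of the mixed moments.

\begin{theorem}\label{thm:all}
Let $k\ge1$. For $1\le i\le k$, let $S_i(c)$ be a sum \eqref{eq:def} or its complex conjugate, formed with a lattice $L_i$ of odd rank and with indices whose product $m_in_i$ is a positive square. Then
\[
\sum_{c\le X}\frac{S_1(c)\cdots S_k(c)}{c^{k/2}}=XP(\log X)+O(X^{1-\delta})
\]
for some polynomial $P$, where $\delta>0$ depends only on $k$. For the moment $\sum_{c\le X}c^{-k}|S_1(c)|^{2k}$, the polynomial has degree $\binom{2k}{k}-1$ and positive leading coefficient.
\end{theorem}

\begin{remark*}
The proof also applies to the sums $A_c(n)$ in Rademacher's formula for the partition function. For each $n\ge1$ it gives
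\begin{equation}\label{eq:rad}
\sum_{c\le X}\frac{|A_c(n)|^2}{c}=C_nX+O(X^{1-\delta}),\qquad C_n>0.
\end{equation}
\end{remark*}

\begin{remark*}
Our values of $\delta$ are effective but very small. We do not obtain the moments of order greater than two when $mn$ is not a square. We prove nothing for even $g$, so \eqref{eq:LS} itself remains open.
\end{remark*}

Both theorems come from an asymptotic formula for Weyl sums over the roots of reducible polynomials. Section~\ref{sec:weyl} contains this formula and the deduction of Theorems~\ref{thm:square} and~\ref{thm:all}. Section~\ref{sec:background} collects the tools we need, and the formula is proved in Section~\ref{sec:proof}. Implied constants may depend on $\ep$ and on the lattices, indices, and polynomials under discussion.

\section{Weyl sums for reducible polynomials}\label{sec:weyl}

For $f\in\Z[x]$ and an integer $h\ne0$, let
\[
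\Sigma_{f,h}(X)=\sum_{c\le X}\ \sum_{\substack{\nu(c)\\f(\nu)\equiv0(c)}}e_c(h\nu).
\]
Hooley \cite{H64} proved that $\Sigma_{f,h}(X)=o(X)$ when $f$ is irreducible of degree at least $2$. If $f$ has $K$ distinct irreducible factors and no repeated factor, the sum has about $X(\log X)^{K-1}$ terms, and the rational roots are expected to produce a main term of size $X$. The closest earlier work is the following.

\begin{proposition*}[Dartyge--Martin, Theorems 1, 2, and 4 of \cite{DM}]
Let $f$ be a product of $K$ primitive linear polynomials, no two of them proportional. Then, for some constant $C_{f,h}$,
\[
\Sigma_{f,h}(X)=
\begin{cases}
C_{f,h}X+O(X^{4/5+\ep})&\text{if }K=2,\\
C_{f,h}X+O\big(X(\log X)^{K-5}(\log\log X)^6\big)&\text{if }K=3,4,\\
O\big(X(\log X)^{K-5}(\log\log X)^6\big)&\text{if }K\ge5.
\end{cases}
\]
For $f=x(x^2+1)$ we have $\Sigma_{f,1}(X)=C_{f,1}X+O\big(X(\log X)^{1/\sqrt2-1+\ep}\big)$.
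\end{proposition*}

We obtain an asymptotic formula with a power saving for every $K$, and for every reducible separable cubic.

\begin{theorem}\label{thm:poly}
Suppose that $f\in\Z[x]$ is either a product of pairwise nonproportional linear polynomials, or the product of a linear polynomial and an irreducible quadratic. Then
\[
\Sigma_{f,h}(X)=C_{f,h}X+O(X^{1-\delta}),
\]
where $\delta>0$ depends only on $\deg f$.
\end{theorem}

For the moments we need a version that allows repeated roots and periodic weights. For $(c,M)=1$ we define sums $W(c;M)$ of two types.

\begin{enumerate}
\item[(A)] Fix integers $a_1,\dots,a_K$, not necessarily distinct, and let
\[
W(c;M)=\sum_{c=u_1\cdots u_K}e_c(\bar M\nu).
\]
Here the $u_i$ are pairwise coprime positive integers, and $\nu$ is determined by $\nu\equiv a_i\pmod{u_i}$. Let $J$ be the largest multiplicity of a value among the $a_i$. Let $N_0$ be the product of $K!$ and all of the nonzero differences $a_i-a_j$.
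\item[(B)] Fix integers $b$ and $D$, with $D$ not a square. Let $\varrho_D(u)$ be the number of square roots of $D$ modulo $u$. With $\varrho=1$ or $\varrho=\varrho_D$, let
\[
W(c;M)=\sum_{\substack{c=ur\\(u,r)=1}}\varrho(u)\sum_{\substack{\nu(r)\\(\nu-b)^2\equiv D(r)}}e_r(\bar{Mu}\,\nu).
\]
Here we set $K=2$, $J=1$, and $N_0=2D(b^2-D)$.
\end{enumerate}
Call $M\in\Z^+$ \emph{admissible} if it is divisible by $8$ and by every prime factor of $N_0$. Put $\chi=\pfrac D\cdot$ when $\varrho=\varrho_D$, and $\chi=1$ in all other cases. If $M$ is admissible and $\lambda$ is a function on $(\Z/M\Z)^\times$, we extend $\lambda$ by zero and write $\vprod\lambda$ for its mean over the reduced classes on which $\chi=1$.

\begin{theorem}\label{thm:uniform}
Let $W$ be of type \textup{(A)} or \textup{(B)}. There is a $\delta>0$, depending only on $K$, such that
\begin{equation}\label{eq:uniform}
\sum_{c\le X}\lambda(c)W(c;M)=XP(\log X)+O(MX^{1-\delta}),
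\end{equation}
uniformly for admissible $M$ and for functions $\lambda$ on $(\Z/M\Z)^\times$ with $|\lambda|\le1$. The polynomial $P(y)$ has degree at most $J-1$, and its coefficients are $O(M^\ep)$.

Suppose further that $W$ is of type \textup{(B)}, or that $0$ occurs among the $a_i$ more often than any other value. Then the coefficient of $y^{J-1}$ is $\vprod\lambda$ times a positive number that depends only on $W$ and on the set of primes dividing $M$.
\end{theorem}

The remaining theorems follow from Theorem~\ref{thm:uniform} and Lemma~\ref{lem:salie} below.

\begin{proof}[Proof of Theorems~\ref{thm:square}, \ref{thm:all}, and \ref{thm:poly}]
We start with a general observation. Let $N$ be admissible, and suppose that a sequence $\mathcal S$ satisfies
\begin{equation}\label{eq:shape}
\mathcal S(c_0c)=\lambda_{c_0}(c)W(c;Nc_0)\qquad\text{for }c_0\mid N^\infty,\ (c,N)=1,
\end{equation}
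where the $\lambda_{c_0}$ are uniformly bounded functions on $(\Z/Nc_0\Z)^\times$. Apply \eqref{eq:uniform} for each $c_0\le X^{1/2}$. There are $O(X^\ep)$ such $c_0$, and each gives an error $O(X^{1-\delta/2})$. The larger $c_0$ contribute $O(X^{1/2+\ep})$, and so do their main terms. Hence
\begin{equation}\label{eq:sumc0}
\sum_{c\le X}\mathcal S(c)=X\sum_{c_0\mid N^\infty}\frac1{c_0}P_{c_0}\Big(\log\frac X{c_0}\Big)+O(X^{1-\delta/3}),
\end{equation}
and the series is a polynomial in $\log X$ of degree at most $J-1$. If the last part of Theorem~\ref{thm:uniform} applies, every $\lambda_{c_0}$ is nonnegative, and $\lambda_1(1)>0$, then the coefficient of $(\log X)^{J-1}$ is positive. In each of the following cases, a sufficiently divisible $N$ is admissible.

For Theorem~\ref{thm:all}, write $m_in_i=b_i^2$ and apply Lemma~\ref{lem:salie} to each $S_i$. Modulo each prime power exactly dividing $c$, the square roots of $b_i^2$ are $\pm b_i$. A choice of one root for each $i$ therefore amounts to a factorization $c=\prod_\epsilon u_\epsilon$ into pairwise coprime factors indexed by $\epsilon\in\{\pm1\}^k$. So $\mathcal S(c)=c^{-k/2}\prod_iS_i(c)$ satisfies \eqref{eq:shape}, with $W$ of type (A), $K=2^k$, and
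\[
a_\epsilon=N\sum_i\epsilon_ib_i/\Delta_i.
\]
For $c^{-k}|S_1(c)|^{2k}$, the value $0$ occurs $\binom{2k}k$ times and all other values occur less often. The weights are then nonnegative, with $\lambda_1=|\Delta_1|^{-k}$. This proves Theorem~\ref{thm:all} and the square case of Theorem~\ref{thm:square}.

Suppose that $mn$ is not a square. Two square roots $\ell,\ell'$ of $mn$ modulo $c$ determine a coprime factorization $c=ur$ with $\ell'\equiv-\ell\pmod u$ and $\ell'\equiv\ell\pmod r$. Therefore
\[
\bigg(\sum_{\ell^2\equiv mn(c)}e_c(\bar{\Delta c_0}\,\ell)\bigg)^2=\sum_{\substack{c=ur\\(u,r)=1}}\varrho_{mn}(u)\sum_{\ell^2\equiv mn(r)}e_r(2\,\bar{\Delta c_0u}\,\ell).
\]
This is $W(c;Nc_0)$ of type (B), with $b=0$, $D=(2N/\Delta)^2mn$, and $\varrho=\varrho_D$. Theorem~\ref{thm:square} follows from Lemma~\ref{lem:salie} and \eqref{eq:sumc0}. The sum $A_c(n)$ is a fixed linear combination of sums $S_{\alpha,\beta}(1,1-24n,c)$ for a lattice of rank one \cite[Section~2]{AAW}, and $A_1(n)=1$. So the same argument gives \eqref{eq:rad}.

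For Theorem~\ref{thm:poly}, the Chinese remainder theorem writes the sum over the roots modulo $c_0c$ as
\[
\sum_{f(\nu_0)\equiv0(c_0)}e_{c_0}(h\bar c\nu_0)\sum_{f(\nu)\equiv0(c)}e_c(\bar{Nc_0}\,hN\nu).
\]
The first factor is bounded because $f$ has nonzero discriminant. If $f$ splits over $\Q$, the second factor is of type (A) with $J=1$, the $a_i$ being the roots of $f$ multiplied by $hN$. Otherwise these multiples of the roots are $a$ and $a+b\pm\sqrt D$ with $a,b,D\in\Z$. The second factor is then $e_c(a\bar{Nc_0})W(c;Nc_0)$, with $W$ of type (B) and $\varrho=1$. By the reciprocity formula
\begin{equation}\label{eq:recip}
e_c(a\bar M)=e_M(-a\bar c)\,e(a/Mc)=e_M(-a\bar c)+O(1/c),
\end{equation}
the extra factor can be absorbed into $\lambda_{c_0}$ at a total cost of $O(X^\ep)$. Now apply \eqref{eq:sumc0}.
\end{proof}

\section{Background}\label{sec:background}

For $x\in\Q$ and a prime $p$, let $\psi_p(x)=e(y)$, where $y\in\Z[1/p]$ is such that $x-y$ is $p$-integral. Then
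\begin{equation}\label{eq:product}
\prod_p\psi_p(x)=e(x),\qquad e_c(\bar M\nu)=\prod_{p\mid c}\psi_p\Big(\frac\nu{Mc}\Big).
\end{equation}
The \emph{$p$-part} of a nonzero integer is the largest power of $p$ that divides it. An exponential involving the inverse of a nonunit is read as $0$.

\subsection{Kloosterman sums and quadratic roots}

The next lemma is a form of the identities of Sali\'e, Kohnen \cite{kohnen}, and \cite{AAW}. We prove it because we need to know that the factor at the bad primes is periodic and bounded for all $mn\ne0$.

\begin{lemma}\label{lem:salie}
Suppose that $g$ is odd and $mn\ne0$, and fix a positive multiple $N$ of $8\Delta mn$. For $c_0\mid N^\infty$ and $(c,N)=1$ we have
\[
\frac{S_{\alpha,\beta}(m,n,c_0c)}{\sqrt{c_0c}}=\lambda_{c_0}(c)\sum_{\ell^2\equiv mn(c)}e_c(\bar{\Delta c_0}\,\ell),
\]
where $\lambda_{c_0}$ has period $Nc_0$, $\lambda_{c_0}\ll1$, and $|\lambda_1|=|\Delta|^{-1/2}$. The sum over $\ell$ is real.
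\end{lemma}

\begin{proof}
Fix representatives $\alpha,\beta\in L'$. Shintani's formula for $\rho_{\alpha\beta}$ (\cite{shintani}; see \cite[Section~3.2]{AAW}) gives
\begin{equation}\label{eq:shintani}
\frac{S_{\alpha,\beta}(m,n,c)}{\sqrt c}=\frac{\zeta\,e_c(\vprod{\alpha,\beta})}{\sqrt{|\Delta|}}\,\mathcal T(1,c),\qquad
\mathcal T(h,c)=c^{-\frac{g+1}2}\sum_{d(c)^\times}\sum_{r\in L/cL}e_c(hF(d,r)),
\end{equation}
where $\zeta$ is a fixed root of unity and
\[
F(d,r)=d^{-1}\Big(\frac m{2\Delta}-q(\alpha+r)\Big)+\vprod{\beta,r}+d\Big(\frac n{2\Delta}-q(\beta)\Big).
\]
This Laurent polynomial has integer coefficients, so $\mathcal T(1,c_0c)=\mathcal T(\bar c,c_0)\mathcal T(\bar c_0,c)$.

Suppose that $(c,hN)=1$. Completing the square, we have
\[
F(d,r)+\vprod{\alpha,\beta}=\frac{md^{-1}+nd}{2\Delta}-d^{-1}q(\alpha+r-d\beta).
\]
Let $\ep_c=1$ or $i$ according as $c\equiv1$ or $3\pmod4$. Since $g$ is odd, the Gauss sum over $r$ equals $\pfrac{-2hd\Delta}c\ep_c^gc^{g/2}$ (see \cite[Section~3.3]{AAW}). Sali\'e's formula \cite[Lemma~12.4]{IK} states that
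\[
\sum_{d(c)^\times}\pfrac dce_c(A\bar d+Bd)=\pfrac Ac\ep_c\sqrt c\sum_{y^2\equiv AB(c)}e_c(2y)\qquad\text{if }(2AB,c)=1.
\]
With $\ell_0=\Delta\vprod{\alpha,\beta}\in\Z$, we obtain
\[
\mathcal T(h,c)=\pfrac{(-1)^{(g-1)/2}m}c\,e_c(-h\bar\Delta\ell_0)\sum_{\ell^2\equiv mn(c)}e_c(h\bar\Delta\ell).
\]
By reciprocity, the stated formula holds with
\[
\lambda_{c_0}(c)=\frac\zeta{\sqrt{|\Delta|}}\pfrac{(-1)^{(g-1)/2}m}c\,e_{\Delta c_0}(\ell_0\bar c)\,\mathcal T(\bar c,c_0).
\]

It remains to show that $\mathcal T(h,p^j)\ll1$ for $p\mid N$ and $p\nmid h$. Let $i=\lfloor j/2\rfloor$. Translating $(d,r)$ by multiples of $p^{j-i}$, we may restrict the sum to the points where $\nabla F\equiv0\pmod{p^i}$. At such a point the derivatives in $r$ give $\alpha+r\in d\beta+p^iL'\otimes\Z_p$. The derivative in $d$ then gives $nd^2\equiv m\pmod{p^i}$. Since $mn\ne0$, this leaves $O(1)$ classes $(d,r)$ modulo $p^i$. So there are $O(p^{j(g+1)/2})$ terms, as required.
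\end{proof}

\subsection{Multiplicative functions with periodic weights}

\begin{lemma}\label{lem:perron}
Let $\varrho(u)=j^{\omega(u)}$ with $1\le j\le K$, or let $\varrho=\varrho_D$ and $j=1$. There are $A,\eta>0$, depending only on $K$, with the following property. If $M'$ is admissible and $\phi$ is a function on $(\Z/M'\Z)^\times$ with $|\phi|\le1$, then
\[
\sum_{u\le x}\varrho(u)\phi(u)=\vprod\phi\,x\,\Pi_{M'}(\log x)+O\big((M')^Ax^{1-\eta}\big),
\]
where
\[
x\,\Pi_{M'}(\log x)=\operatorname*{Res}_{s=1}\ \frac{x^s}s\prod_{p\nmid M'}\Big(1+\frac{\varrho(p)}{p^s-1}\Big).
\]
The polynomial $\Pi_{M'}$ has degree $j-1$, positive leading coefficient, and coefficients of size $O((M')^\ep)$.
\end{lemma}

\begin{proof}
Expand $\phi$ in Dirichlet characters $\xi$ modulo $M'$. The series $\sum\varrho(u)\xi(u)u^{-s}$ equals $L(s,\xi)^j$ in the first case and $L(s,\xi)L(s,\xi\chi)$ in the second, times an Euler product that converges absolutely and is uniformly bounded for $\Re s\ge\frac34$. It has a pole at $s=1$ only for $\xi\in\{1,\chi\}$. For these $\xi$ the series is the displayed product, and their Fourier coefficients add up to $\vprod\phi$. Perron's formula and the convexity bound give the result.
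\end{proof}

\subsection{Incomplete exponential sums}

We use Weil's bound in the following form \cite{bombieri}. If $G\in\F_p(t)$ has bounded degree and has a simple pole in $\bar\F_p$, then $\sum_te_p(G(t))\ll\sqrt p$, where $t$ runs over the points of $\F_p$ that are not poles. The next lemma is a version of the $q$-analogue of van der Corput's method, due to Heath-Brown and to Graham and Ringrose (see \cite{GR,HB}).

\begin{lemma}\label{lem:vdc}
Fix an integer $C\ge1$. Let $2\le R\le H^{1/2}$, and let $r$ be squarefree with $R\le r\le H^2/R$. Suppose that the following functions on $\Z$ are all bounded by $1$.
\begin{enumerate}
\item For each $p\mid r$, the function $\phi_p$ has period $p$. Outside at most $C$ classes it equals $e_p(G_p(t))$, where $G_p\in\F_p(t)$ has degree at most $C$ and has a simple pole in $\bar\F_p$.
\item The functions $\Phi_i$ have periods $r_i\le H/R$ coprime to $r$, with $\prod_i r_i\le H^C$.
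\end{enumerate}
Then there is an $\eta>0$, depending only on $C$, such that for every interval $\mathcal I$ of length at most $CH$,
\[
\sum_{t\in\mathcal I}\ \prod_i\Phi_i(t)\prod_{p\mid r}\phi_p(t)\ll H^{1+\ep}R^{-\eta}.
\]
\end{lemma}

\begin{proof}
Call the sum $\Sigma$. Whenever $r_ir_j\le H/R$ with $i\ne j$, merge $\Phi_i$ and $\Phi_j$. When this stops, all periods but at most one exceed $H^{1/4}$. We may therefore assume that there are exactly $d=4C+1$ functions $\Phi_i$.

Let $F$ be supported on an interval of length $O(H)$. Averaging over the shifts $t\mapsto t+jr_i$ with $1\le j\le R$ and applying Cauchy's inequality, we get
\[
\Big|\frac1H\sum_t\Phi_i(t)F(t)\Big|^2\ll\frac1R\sum_{|j|\le R}\Big|\frac1H\sum_tF(t)\bar{F(t+jr_i)}\Big|.
\]
Use this once for each $i$. Writing $h=(j_1r_1,\dots,j_dr_d)$, we obtain
\[
\Big|\frac\Sigma H\Big|^{2^d}\ll\frac1{R^d}\sum_{|j_1|,\dots,|j_d|\le R}\Big|\frac1H\sum_{t\in\mathcal I_h}\prod_{p\mid r}\phi_{p,h}(t)\Big|.
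\]
Here $\mathcal I_h\subseteq\mathcal I$ is an interval, and outside $O(1)$ classes modulo $p$,
\[
\phi_{p,h}(t)=e_p\Big(\sum_{\omega\in\{0,1\}^d}(-1)^{|\omega|}G_p(t+\omega\cdot h)\Big).
\]

Fix a simple pole $t_p$ of $G_p$. It is also a simple pole of the last phase, unless $t_p+\omega\cdot h$ is a pole of $G_p$ for some $\omega\ne0$. Let $r_h$ be the product of the primes $p\mid r$ for which this happens. Completing the sum and applying Weil's bound, we find that
\[
\frac1H\sum_{t\in\mathcal I_h}\prod_{p\mid r}\phi_{p,h}(t)\ll H^\ep\Big(\frac1r+\frac1H\Big)\sqrt{rr_h}\ll H^\ep\sqrt{r_h/R}.
\]
This is $O(H^\ep R^{-1/4})$ if $r_h\le R^{1/2}$. Otherwise there are $\omega\ne0$ and a divisor $r'>R^{2^{-d-1}}$ of $r$ such that $\omega\cdot h$ lies in a set of $O(H^\ep)$ classes modulo $r'$ that depends only on $r'$. Since the $r_i$ are units modulo $r'$, the proportion of such $h$ is $O(H^\ep R^{-2^{-d-1}})$. So we can take $\eta=2^{-2d-1}$.
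\end{proof}

The last lemma is Karatsuba's method for bilinear sums of reciprocals \cite{karatsuba} (see also \cite{BG}), averaged over the modulus.

\begin{lemma}\label{lem:karatsuba}
Let $T^{1/3}\le A_1,A_2\le T$. Let $\mathcal M(r)$ be the maximum of
\[
\Big|\sum_{x\le A_1}\sum_{y\le A_2}\xi_x\eta_y\,e_r(h\bar{xy})\Big|
\]
over $(h,r)=1$ and $|\xi_x|,|\eta_y|\le1$. Then $\sum_{T<r\le2T}\mathcal M(r)\ll A_1A_2T^{17/18+\ep}$.
\end{lemma}

\begin{proof}
Let $N_i(z)$ count the solutions of $\bar x_1+\bar x_2+\bar x_3\equiv z\pmod r$ with $1\le x_j\le A_i$, and let $E_i(r)=\sum_{z(r)}N_i(z)^2$. Two applications of H\"older's inequality give, for some $|\theta_x|\le1$,
\[
\mathcal M(r)^3\le A_1^2\sum_{z(r)}N_2(z)\Big|\sum_{x\le A_1}\theta_xe_r(h\bar xz)\Big|\le A_1^2A_2^2\,E_2(r)^{1/6}\big(rE_1(r)\big)^{1/6}.
\]
Consider the rational number $\frac1{x_1}+\frac1{x_2}+\frac1{x_3}-\frac1{x_4}-\frac1{x_5}-\frac1{x_6}$. If it is zero then $x_1\cdots x_6$ is squarefull, which happens for $O(A_i^{3+\ep})$ tuples. If it is not zero then its numerator has $O(T^\ep)$ divisors. Hence
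\[
\sum_{T<r\le2T}E_i(r)\ll T^\ep(TA_i^3+A_i^6)\ll T^\ep A_i^6.
\]
The lemma follows from H\"older's inequality in $r$.
\end{proof}

\section{Proof of Theorem~\ref{thm:uniform}}\label{sec:proof}

Let $X$ be large. Let $\tau>0$ be small in terms of $K$; it is chosen in Section~\ref{sec:main}. Let $Y$ be the power of $2$ with $X^\tau\le Y<2X^\tau$, and put
\[
R=X^{\tau/(1000K^3)}.
\]
If $M>R$ and $\delta$ is small, then both the sum and the main term in \eqref{eq:uniform} are absorbed by the error term. So we assume that $M\le R$. We call a quantity \emph{negligible} if it is $O(X^{1-\delta})$ for some $\delta>0$ depending only on $K$. The letter $\eta$ denotes a positive number depending only on $K$, not always the same one.

The proof has three steps.
\begin{enumerate}
\item We extract the main term from the factorizations in which all of the large factors belong to a single rational root.
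\item We show that a sum over a box of lattice points is controlled by sums over lines whose $2\times2$ minors have no prime factor as large as the length of the line.
\item We show that, on a line, reciprocity turns the summand into a product of periodic functions whose periods come from these minors. Then we apply Lemma~\ref{lem:vdc}.
\end{enumerate}
The second step is the main point. When several factors of $c$ have about the same size, a sum over one of them is too short for its modulus, and the other factors may well be prime. Moving the factors together replaces them by new moduli, whose factorization we can control.

\subsection{The main term}\label{sec:main}

In type (A), fix a value $a$ that occurs exactly $j\ge1$ times among the $a_i$. Consider the terms with $u_i\le Y$ for every $i$ such that $a_i\ne a$. Let $r$ be the product of these $u_i$ and write $c=ur$. Given these small factors, each $u$ coprime to $Mr$ arises in $\varrho(u)=j^{\omega(u)}$ ways. In type (B), take $a=0$ and $j=1$, and consider the terms with $r\le Y$.

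By \eqref{eq:recip}, up to a total error $O(X^\ep)$ the summand is $\varrho(u)\phi(u)$, where
\[
\phi(u)=\lambda_a(ur)\,e_r\big(\bar{Mu}(\nu-a)\big),\qquad\lambda_a(c)=\lambda(c)e_M(-a\bar c).
\]
Since $M$ is admissible, $(\nu-a,r)=1$. Also $\chi(r)=1$ for every $r$ that occurs. The Chinese remainder theorem therefore shows that the mean of $\phi$ modulo $Mr$ is
\[
\vprod\phi=\vprod{\lambda_a}\mu(r)/\varphi(r).
\]
We apply Lemma~\ref{lem:perron} with $M'=Mr$ and $x=X/r$. The errors add up to $O(Y^K(MY^K)^AX^{1-\eta})$, and we fix $\tau$ so small that this is negligible.

Let $\sigma(r)=(K-j)^{\omega(r)}$ in type (A) and $\sigma(r)=\varrho_D(r)$ in type (B). Removing the size restriction on the small factors changes the main terms by $O(X^{1+\ep}/Y)$. Thus our terms contribute $XP_a(\log X)$ and a negligible error, where
\[
P_a(y)=\vprod{\lambda_a}\sum_{(r,M)=1}\frac{\mu(r)\sigma(r)}{r\varphi(r)}\,\Pi_{Mr}(y-\log r).
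\]
For every admissible $M$ we define $P=\sum_aP_a$. Its degree is at most $J-1$ and its coefficients are $O(M^\ep)$. The coefficient of $y^{j-1}$ in $P_a$ is the leading coefficient of $\Pi_M$ multiplied by
\[
\vprod{\lambda_a}\prod_{p\nmid M}\Big(1-\frac{\sigma(p)}{p(p-1+\varrho(p))}\Big).
\]
The product is positive because $\sigma(p)\le K<p$. This gives the last assertion of Theorem~\ref{thm:uniform}.

In type (A), at most $Y^K$ terms have been counted for more than one value of $a$. Each term that has not been counted has $u_i,u_j>Y$ for some $i,j$ with $a_i\ne a_j$. In type (B), the terms that have not been counted have $r>Y$. It remains to show that these terms are negligible.

\subsection{Covering a box by lines}\label{sec:cover}

Let $I$ be an index set with $2\le|I|\le K$. Put $V=R^{5K}$ and suppose that $V^{4K^2}\le H\le X$. For each $i\in I$ take an interval of length $U_i$ contained in $[-2U_i,2U_i]$, where
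\[
HR\le U_i\le HV.
\]
Let $\mathcal B\subset\Z^I$ be the set of integer points in the product of these intervals. Fix a positive integer $w\le X^2$.

By a \emph{line} we mean a set $u+\Z v\subset\Z^I$, where the $v_i\in[U_i/H,2U_i/H]$ are distinct primes. A line contains at most $H+1$ points of $\mathcal B$. The integers
\[
s_{ij}=u_iv_j-u_jv_i,\qquad s=\prod_{i<j}s_{ij}
\]
do not depend on the choice of $u$ on the line. We call the line \emph{good} if $s\ne0$ and
\begin{enumerate}
\item[(a)] each $s_{ij}$ with $i\neq j$ has a prime factor in $[V^3,2V^3]$, and
\item[(b)] for every prime $p$, either the $p$-part of $s$ is at most $R$, or else $p\le H/R$ and $p\parallel ws$.
\end{enumerate}
The next proof uses Tur\'an's variance argument \cite{turan}. The idea of approximating the constant function by an average over moduli of a chosen shape also underlies Jutila's circle method \cite{jutila}.

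\begin{lemma}\label{lem:cover}
If $f$ is supported on $\mathcal B$ and $|f|\le1$, then
\[
\frac1{|\mathcal B|}\sum_uf(u)\ll X^\ep R^{-1/(2K^2)}+X^\ep\max_{\mathcal L\text{ good}}\ \frac1H\Big|\sum_{u\in\mathcal L}f(u)\Big|.
\]
\end{lemma}

\begin{proof}
Choose disjoint sets $\mathcal V_i$ of primes in $[U_i/H,2U_i/H]$, each with $\gg R/\log R$ elements. For $i<j$, choose disjoint sets $\mathcal P_{ij}$ of primes in $[V^3,2V^3]$ with $\Lambda_{ij}:=\sum_{p\in\mathcal P_{ij}}1/p\gg1/\log X$. For $v\in\prod_i\mathcal V_i$ define
\[
F_v(u)=\prod_{i<j}\frac{\#\{p\in\mathcal P_{ij}:p\mid u_iv_j-u_jv_i\}}{\Lambda_{ij}},
\]
and let $F(u)$ be the mean of $F_v(u)$ over $v$. Each $F_v$ is constant on the lines with direction $v$.

We first show that $F$ is close to $1$ in mean square. Expanding $F_v$ or $F_vF_{v'}$ gives systems of congruences whose modulus is at most $(2V^3)^{K^2}\le H$. Since $U_i\ge HR$, the proportion of $\mathcal B$ satisfying such a system is $1+O(1/R)$ times the product of the local densities. A single congruence $p\mid u_iv_j-u_jv_i$ has density $1/p$. Hence $F_v$ has mean $1+O(1/R)$ on $\mathcal B$.

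In $F_vF_{v'}$ a prime $p\in\mathcal P_{ij}$ may occur twice. The two congruences then have determinant $\pm(v_iv_j'-v_jv_i')$, which is less than $p$ in absolute value. It is nonzero if $v_i\ne v_i'$, and in that case the density is $1/p^2$. So $F_vF_{v'}$ has mean $1+O(1/R)$ whenever $v_i\ne v_i'$ for all $i$. The remaining pairs $(v,v')$ have proportion $O(X^\ep/R)$, and for them the mean is $\ll\prod(1+\Lambda_{ij}^{-1})\ll X^\ep$. It follows that
\[
\frac1{|\mathcal B|}\sum_{u\in\mathcal B}(F(u)-1)^2\ll\frac{X^\ep}R.
\]
By Cauchy's inequality, it is now enough to estimate $|\mathcal B|^{-1}\sum_uf(u)F_v(u)$ for each fixed $v$.

Let $Z=R^{1/K^2}$. Call $u\in\mathcal B$ \emph{exceptional} if one of the following holds for some $i<j$:
\begin{enumerate}
\item $s_{ij}=0$;
\item $s_{ij}$ is divisible by a prime power $p^e>Z$ with $e\ge2$;
\item $s_{ij}$ shares a prime factor $p>Z$ with $w$;
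\item $s_{ij}$ shares a prime factor $p>Z$ with some $s_{kl}$, where $k\ne l$ and $l\notin\{i,j\}$.
\end{enumerate}
We have $|s_{ij}|\le8U_iU_j/H$, and each value of $s_{ij}$ comes from at most $H+1$ pairs $(u_i,u_j)$. So (1) holds for a proportion $O(1/HR^2)$ of $\mathcal B$. As $F_v\ll X^\ep H$ everywhere, these points can be discarded. At all other points $F_v\ll X^\ep$. The same count shows that (2) and (3) hold for a proportion $O(X^\ep Z^{-1/2})$.

For (4), fix every coordinate except $u_l$, with $s_{ij}\ne0$. This leaves $O(\log X)$ choices for $p$. If $p\ne v_k$, then $p\mid s_{kl}$ confines $u_l$ to one class modulo $p$. If $p=v_k$, then $p\mid s_{kl}$ forces $v_k\mid u_k$. So (4) holds for a proportion $O(X^\ep/Z)$.

Whether $u$ is exceptional depends only on its line. Suppose that $u$ is not exceptional and that $F_v(u)\ne0$. Then (a) holds. If $p\le Z$, the $p$-part of $s$ is at most $Z^{K^2}=R$. If $p>Z$ divides some $s_{ij}$, then $p\parallel ws$, and (a) gives
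\[
p\le\max(2V^3,\,8HV^2/V^3)\le H/R.
\]
So the line through $u$ is good. Finally, only $O(|\mathcal B|/H)$ lines with direction $v$ meet $\mathcal B$, because each of them contains a point $u\in\mathcal B$ with $u-v\notin\mathcal B$. The lemma follows.
\end{proof}

\subsection{The case of linear factors}

Let $W$ be of type (A). For $u\in(\Z^+)^K$ and $c=u_1\cdots u_K$, put $E(u)=e_c(\bar M\nu)$ if $M,u_1,\dots,u_K$ are pairwise coprime, and $E(u)=0$ otherwise. We first describe $E$ on an arithmetic progression.

Let $I\subseteq\{1,\dots,K\}$ be nonempty. Let $u_i(t)=u_i+tv_i$, where $v_i\in\Z^+$ for $i\in I$, while $v_i=0$ and $u_i>0$ for $i\notin I$. Define $s_{ij}$ and $s$ as in Section~\ref{sec:cover}, with $s=1$ if $|I|=1$, and assume that $s\ne0$. Put
\[
w=M\prod_{i\notin I}u_i,\qquad\gamma_i=\frac1w\prod_{j\in I\setminus\{i\}}\frac{v_i}{s_{ji}},\qquad G(t)=\sum_{i\in I}\frac{a_i\gamma_i}{u_i(t)}.
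\]
Then $ws\gamma_i\in\Z$. With $c(t)=\prod_iu_i(t)$, we have the partial fraction expansion
\begin{equation}\label{eq:pf}
\frac1{Mc(t)}=\sum_{i\in I}\frac{\gamma_i}{u_i(t)}.
\end{equation}

For a prime $p$, set $\phi_p(t)=0$ if $p$ divides two of the numbers $M,u_1(t),\dots,u_K(t)$. Otherwise set
\begin{equation}\label{eq:phi}
\phi_p(t)=\psi_p\bigg(\sum_{\substack{i\in I\\a_i\ne a^*}}\frac{(a^*-a_i)\gamma_i}{u_i(t)}\bigg),\qquad
a^*=\begin{cases}a_l&\text{if }p\mid u_l(t),\\0&\text{if }p\nmid c(t).\end{cases}
\end{equation}

\begin{lemma}\label{lem:line}
The $p$-part of $ws$ is a period of $\phi_p$. Whenever all of the $u_i(t)$ are positive,
\[
E(u(t))=e(G(t))\prod_{p\mid ws}\phi_p(t).
\]
\end{lemma}

\begin{proof}
Each denominator $u_i(t)$ in \eqref{eq:phi} is prime to $p$, and $ws\gamma_i\in\Z$. Also, a prime dividing two of $M,u_1(t),\dots,u_K(t)$ must divide $ws$. This gives the statement about the period, and it shows that $\phi_p=1$ for $p\nmid ws$.

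Both sides of the identity vanish unless $M,u_1(t),\dots,u_K(t)$ are pairwise coprime. In that case \eqref{eq:pf} gives $\phi_p(t)=\psi_p(a^*/Mc(t))\,\psi_p(-G(t))$. Take the product over all $p$ and use \eqref{eq:product}.
\end{proof}

We split the remaining terms into $O(X^\ep)$ boxes $U_i<u_i\le2U_i$, where the $U_i\in\{\frac12,1,2,4,\dots\}$ satisfy $\prod U_i\le X$. In each box, two indices with different $a_i$ have $U_i\ge Y$. We need to show that the sum of $\lambda(c)E(u)$ over the points of the box with $c\le X$ is negligible.

Suppose that $U=U_1$ is the largest of the $U_i$. One of the $K$ intervals $(UR^{-4j-4},UR^{-4j}]$, $1\le j\le K$, contains no $U_i$. For this $j$ put $H=UR^{-4j-1}$. Then $U/V\le H\le U$, so $H\ge V^{4K^2}$. Every index satisfies either $U_i>HR$ or $U_i\le H/R^3$. We call it \emph{large} in the first case and \emph{small} in the second.

\medskip
\noindent\emph{Case 1: every large index $i$ has $a_i=a_1$.}
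There is then a small index $l$ with $a_l\ne a_1$ and $U_l\ge Y$. We fix $u_2,\dots,u_K$, pairwise coprime and prime to $M$, and apply Lemma~\ref{lem:line} with $I=\{1\}$ and $u_1(t)=t$. Here $G(t)\ll1/U$. For $p\mid u_i$ with $i\ge2$ we have
\[
\phi_p(t)=\psi_p\Big(\frac{a_i-a_1}{wt}\Big)\quad\text{if }p\nmid t,\qquad\phi_p(t)=0\quad\text{if }p\mid t.
\]

Let $r$ be the product of the primes that divide $u_l$ exactly once. Then $r\ge R$, apart from $O(RU_l^{1/2})$ values of $u_l$, whose contribution is negligible. For $p\mid r$ we have $p\parallel w$ and $p\nmid a_l-a_1$. So $\phi_p$ satisfies condition (1) of Lemma~\ref{lem:vdc}.

The weight $\lambda(c(t))$ has period $M$. If $p$ divides $M$, or divides $u_i$ for a small index $i$, then $\phi_p$ has period at most $U/R$. If $p\mid u_i$ for a large index $i\ge2$, then $\phi_p$ is just the indicator function of $p\nmid t$, which has period $p$. There are $O(1)$ such primes exceeding $U/R$, and replacing their factors by $1$ affects $O(R)$ values of $t$. Lemma~\ref{lem:vdc}, with $U$ in place of $H$, now bounds the sum over $t$ by $X^\ep UR^{-\eta}$. So the box is negligible.

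\medskip
\noindent\emph{Case 2: some large index, say $2$, has $a_2\ne a_1$.}
Let $I$ be the set of large indices. Fix the $u_i$ with $i\notin I$, pairwise coprime and prime to $M$, and let $w$ be as above. By Lemma~\ref{lem:cover}, it suffices to prove that on every good line
\begin{equation}\label{eq:wantA}
\sum_t\lambda(c(t))E(u(t))\ll X^\ep HR^{-\eta}.
\end{equation}
Here $t$ runs over the integers for which $u(t)$ lies in the box and $c(t)\le X$. These form an interval of length at most $H$, on which $G(t)\ll(2V)^K/HR\le1/R$. By Lemma~\ref{lem:line}, we may replace $E(u(t))$ by $\prod_{p\mid ws}\phi_p(t)$.

Every prime power dividing $w$ is at most $\max(M,2H/R^3)$. By (b), every $\phi_p$ therefore has period at most $H/R$. The product of these periods is at most $|ws|\le H^{O(1)}$.

By (a) and (b), there is a prime $p\in[V^3,2V^3]$ with $p\mid s_{12}$ and $p\parallel ws$. It divides no $v_i$. It does not divide $M$, so it does not divide $a_1-a_2$. The numbers $p\gamma_1$ and $p\gamma_2$ are $p$-adic units, and the other $\gamma_i$ are $p$-integral. For $t$ outside the at most $K$ classes on which $p\mid c(t)$, equation \eqref{eq:pf} shows that $\gamma_1/u_1(t)+\gamma_2/u_2(t)$ is $p$-integral. Hence
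\[
\phi_p(t)=\psi_p(-G(t))=e_p\Big(\frac{(a_2-a_1)\,p\gamma_1}{u_1+tv_1}\Big),
\]
where the fraction is read in $\F_p$. This rational function has a simple pole. Lemma~\ref{lem:vdc} with $r=p$ gives \eqref{eq:wantA}, which completes the proof for type (A).

\subsection{The case of a quadratic factor}

Let $W$ be of type (B). We split the remaining terms into $O(X^\ep)$ ranges $U<u\le2U$ and $T<r\le2T$, where $UT\le X$ and $T\ge Y\ge R^{8000}$.

\medskip
\noindent\emph{Case 1: $U>T^{9/10}$.}
Fix $r$ and $\nu$, and put $h=\bar M\nu$, which is a unit modulo $r$. By completion and Weil's bound for Kloosterman sums,
\begin{equation}\label{eq:incomplete}
\sum_xe_r(h\bar x)\ll T^\ep(A/T+T^{1/2})
\end{equation}
when $x$ runs over a class modulo $M$ in an interval of length at most $A$. This saves a factor $T^{1/20-\ep}$ over $A$ as soon as $A\ge T^{11/20}$, which settles the case $\varrho=1$.

If $\varrho=\varrho_D$, then for $(u,M)=1$ we have
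\[
\varrho_D(u)=\prod_{p\mid u}(1+\chi(p))=\sum_{u=d^2xy}\mu(d)\chi(x).
\]
The terms with $d>R$ contribute $O(X^{1+\ep}/R)$. For $d\le R$, restrict to dyadic ranges $A_1/2<x\le A_1$ and $A_2/2<y\le A_2$. Also fix $x$ and $y$ modulo $M$, so that $\chi(x)\lambda(ur)$ is constant for each $r$.

If $A_1$ or $A_2$ is at least $T^{11/20}$, we apply \eqref{eq:incomplete} to that variable. Otherwise both are at least $T^{7/20}/R^2\ge T^{1/3}$. We then remove the condition that $xy$ lies in an interval by Perron's formula, at the cost of a logarithm, and apply Lemma~\ref{lem:karatsuba}. In total, this range contributes
\[
\ll X^{1+\ep}\big(R^{-1}+M^2T^{-1/20}\big),
\]
which is negligible.

\medskip
\noindent\emph{Case 2: $U\le T^{9/10}$.}
We discard the $O(UT^{-0.23})$ integers $u$ that are divisible by a prime power $p^e>T^{0.46}$ with $e\ge2$. Fix one of the other $u$, prime to $M$, and put $w=Mu$. Every $p$-part of $w$ is at most $T^{0.46}$, with the possible exception of a single prime $p_1\parallel w$. It suffices to show that the sum over $r$ and $\nu$ is $O(X^\ep TR^{-\eta})$.

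As in Hooley's work \cite{H63}, we parametrize the roots by binary quadratic forms. Let $Q$ run over representatives of the finitely many $\SL_2(\Z)$-classes of integral forms of discriminant $4D$. Let $B$ be the integral symmetric bilinear form with $B(z,z)=Q(z)$. The pairs $(r,\nu\bmod r)$ correspond bijectively to the pairs $(Q,z)$, where $z\in\Z^2$ is primitive, $Q(z)>0$, and $z$ is taken modulo the proper automorphs of $Q$. The correspondence is
\[
r=Q(z),\qquad\nu=b+B(z,z'),\qquad\text{where }\det(z,z')=1.
\]
Since $D$ is not a square, the representatives $z$ can be taken in a fixed sector on which $Q(z)\asymp|z|^2$.

Fix $Q$. Put $E(z)=e_r(\bar w\nu)$ if $z$ is primitive and $(r,w)=1$, and $E(z)=0$ otherwise. We need to sum $\lambda(uQ(z))E(z)$ over the points of the sector with $T<Q(z)\le\min(2T,X/u)$. This region lies in a square of side $U_1=U_2\asymp T^{1/2}$ centered at the origin. We apply Lemma~\ref{lem:cover} with $H=U_1/R$. Let $z(t)=z_0+tv$ be a good line, so that $v_1,v_2\in[R,2R]$ and $s=\det(z(t),v)\ne0$. The line meets the region in $O(1)$ intervals of $t$. It suffices to bound the sum over each of them by $X^\ep HR^{-\eta}$.

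Define
\[
G(t)=\frac{bs+B(z(t),v)}{ws\,Q(z(t))}.
\]
On the region we have $G(t)\ll RT^{-1/2}\ll1/R$. If $z(t)$ is primitive, then $v=xz(t)+sz'$ for some $x\in\Z$, and so
\begin{equation}\label{eq:GB}
G(t)=\frac\nu{wr}+\frac x{ws}.
\end{equation}
For $p\mid ws$, put
\[
\phi_p(t)=\begin{cases}
0&\text{if }p\mid z(t)\text{ or }p\mid(w,Q(z(t))),\\
\psi_p(-G(t))&\text{if }p\nmid Q(z(t)),\\
\psi_p(-x/ws)&\text{otherwise}.
\end{cases}
\]
In the last case $p\nmid w$, and $x$ is the unique solution of $xz(t)\equiv v$ modulo the $p$-part of $s$. The $p$-part of $ws$ is thus a period of $\phi_p$. We claim that
\[
E(z(t))=e(G(t))\prod_{p\mid ws}\phi_p(t).
\]
If $z(t)$ is primitive and $(r,w)=1$, this follows from \eqref{eq:product} and \eqref{eq:GB}. Otherwise both sides vanish, because a prime dividing $z(t)$ also divides $s$.

By (b), each $\phi_p$ with $p\ne p_1$ has period at most $\max(RT^{0.46},H/R)=H/R$. The weight $\lambda(uQ(z(t)))$ has period $M$. By (a) and (b), there is a prime $p_0\in[V^3,2V^3]$ with $p_0\mid s$ and $p_0\parallel ws$. If $p_1$ exists, then (b) shows that $p_1\nmid s$, so $p_1\parallel ws$ as well. For $p\in\{p_0,p_1\}$ we have $p\nmid2DQ(v)$, since $0<|Q(v)|\ll R^2$. It follows that $\phi_p(t)=e_p(-pG(t))$ outside at most two classes modulo $p$.

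To locate the poles we use the identities
\[
Q(v)Q(z(t))=B(z(t),v)^2-Ds^2,\qquad B(z(t),v)=B(z_0,v)+tQ(v).
\]
Modulo $p_0$, they show that $p_0G(t)$ is a nonzero constant divided by $B(z(t),v)$, so it has a simple pole. Modulo $p_1$, the denominator of $p_1G(t)$ has two distinct roots and the numerator has degree one, so again there is a simple pole.

We can now apply Lemma~\ref{lem:vdc}, taking its squarefree modulus to be $p_0p_1$, or $p_0$ if $p_1$ does not exist. This modulus lies between $R$ and $4R^{30}T^{9/10}\le H^2/R$. The sum over each interval is therefore $O(X^\ep HR^{-\eta})$, and the proof of Theorem~\ref{thm:uniform} is complete.\qed

\begin{thebibliography}{99}

\bibitem{AAW} N. Andersen, G. Anderson, and A. Woodall, \emph{The Weil bound for generalized Kloosterman sums of half-integral weight}, arXiv:2309.08528.

\bibitem{bombieri} E. Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. 88 (1966), 71--105.

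\bibitem{BG} J. Bourgain and M. Z. Garaev, \emph{Kloosterman sums in residue rings}, Acta Arith. 164 (2014), 43--64.

\bibitem{byk} V. A. Bykovski\u\i, \emph{Spectral expansions of certain automorphic functions and their number-theoretic applications}, Zap. Nauchn. Sem. LOMI 134 (1984), 15--33.

\bibitem{DM} C. Dartyge and G. Martin, \emph{Exponential sums with reducible polynomials}, Discrete Anal. 2019, Paper No.~15.

\bibitem{FM} \'E. Fouvry and P. Michel, \emph{Sommes de modules de sommes d'exponentielles}, Pacific J. Math. 209 (2003), 261--288.

\bibitem{GR} S. W. Graham and C. J. Ringrose, \emph{Lower bounds for least quadratic nonresidues}, in: Analytic Number Theory, Progr. Math. 85, Birkh\"auser, 1990, 269--309.

\bibitem{HB} D. R. Heath-Brown, \emph{The largest prime factor of $X^3+2$}, Proc. London Math. Soc. 82 (2001), 554--596.

\bibitem{H63} C. Hooley, \emph{On the number of divisors of quadratic polynomials}, Acta Math. 110 (1963), 97--114.

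\bibitem{H64} C. Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika 11 (1964), 39--49.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{JL} Y. Jiang and Y.-K. Lau, \emph{Mixed moments of arithmetic functions and Kloosterman sums}, arXiv:2610.10372.

\bibitem{jutila} M. Jutila, \emph{Transformations of exponential sums}, in: Proceedings of the Amalfi Conference on Analytic Number Theory, Univ. Salerno, 1992, 263--270.

\bibitem{karatsuba} A. A. Karatsuba, \emph{Analogues of Kloosterman sums}, Izv. Math. 59 (1995), 971--981.

\bibitem{kohnen} W. Kohnen, \emph{Fourier coefficients of modular forms of half-integral weight}, Math. Ann. 271 (1985), 237--268.

\bibitem{LS} X. Li and P. Sarnak, \emph{Number variance for $\SL(2,\Z)\backslash\mathbb H$}, preprint, 2004.

\bibitem{louvel} B. Louvel, \emph{The first moment of Sali\'e sums}, arXiv:1107.5282.

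\bibitem{shintani} T. Shintani, \emph{On construction of holomorphic cusp forms of half integral weight}, Nagoya Math. J. 58 (1975), 83--126.

\bibitem{turan} P. Tur\'an, \emph{On a theorem of Hardy and Ramanujan}, J. London Math. Soc. 9 (1934), 274--276.

\bibitem{weil} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 204--207.

\bibitem{xi} P. Xi, \emph{Horizontal moments of Kloosterman sums and a density version of sieves}, arXiv:2610.11083.

\end{thebibliography}

\end{document}
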